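\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\al=\alpha
\let\d=\delta
\let\e=\varepsilon
\let\f=\frac
\let\om=\omega
\let\Om=\Omega
\let\na=\nabla
\let\pa=\partial
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\Rey{\mathsf{Re}}
\def\dv{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Enhanced dissipation of viscous vortices]
{Enhanced dissipation of viscous vortices beyond the stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear enhanced dissipation for vortices under $L^2$ perturbations whose size is independent of the Reynolds number $\Rey$. In a disc with the free boundary condition, every strictly decreasing vortex recovers its symmetry at the optimal rate $\Rey^{1/3}$ after a waiting time. Moreover, every flow in the disc with nonnegative vorticity, of any size, is axisymmetric up to a relative error $C\exp(-c\,\Rey^{1/3})$ after a universal multiple of the diffusion time. For the Oseen vortex in the plane we obtain a weaker, time-averaged result.
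\end{abstract}

\section{introduction}

We study the two-dimensional Navier-Stokes equations in vorticity form
\begin{equation}\label{NS}
\pa_t\om-\nu\Delta\om+u\cdot\na\om=0,\qquad \dv u=0,\quad \pa_1u^2-\pa_2u^1=\om,
\end{equation}
in the plane and in the unit disc $\D$. We write $v[\om]$ for the velocity with vorticity $\om$. For a function $f$ of $(r\cos\theta,r\sin\theta)$, we denote by $\overline f$ its average in $\theta$ and set $f_{\ne}=f-\overline f$.

In the plane, a solution with circulation $\Gamma>0$ can be written as $\om=\f{\Gamma}{\nu t}w(\log t,\f x{\sqrt{\nu t}})$, where
\begin{equation}\label{SS}
\pa_\tau w+\al\, v[w]\cdot\na w=Lw,\qquad L=\Delta+\f\xi2\cdot\na+1,
\end{equation}
and $\al=\Gamma/\nu$ is the circulation Reynolds number. The Oseen vortex is the steady state $\cG=\f1{4\pi}e^{-|\xi|^2/4}$. Gallay and Wayne \cite{GW} showed that it attracts all integrable solutions of unit mass. The linearized operator is $L-\al\Lambda$, with
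\[
\Lambda f=v[\cG]\cdot\na f+v[f]\cdot\na\cG .
\]
Let $Y=L^2(\R^2,\cG^{-1}d\xi)$ and let $Y_\perp$ be the orthogonal complement of $\ker\Lambda$ in $Y$. Settling a conjecture of Gallay \cite{Ga1}, Li, Wei and Zhang \cite{LWZ} proved the sharp bound
\begin{equation}\label{LWZ}
\sup_{\lambda\in\R}\big\|(L-\al\Lambda-i\lambda)^{-1}\big\|_{Y_\perp\to Y_\perp}\le C\al^{-\f13},\qquad \al\ge1 .
\end{equation}
At the linear level, therefore, a strong vortex becomes axisymmetric in a time $\al^{-1/3}$, much shorter than the diffusion time. See \cite{BL} for the physical mechanism and \cite{BCV} for the inviscid linear theory.

Gallay \cite{Ga2} deduced from \eqref{LWZ} a nonlinear result, which requires $\|w_0-\cG\|_Y\lesssim\al^{-5/6}/\log\al$. Restrictions of this kind, called stability thresholds, are usual in the subject. We refer to \cite{MZ} for the Couette flow, \cite{LX,CJWZ} for the Kolmogorov flow and \cite{LZZ,Zh} for the Poiseuille flow. A size independent of the viscosity is allowed near the Couette flow in \cite{BMV}, for perturbations of Gevrey regularity. At low regularity there are real obstructions: perturbations above the threshold can be amplified \cite{LMZ}, and they can form cat's eyes or tripoles which the shear does not destroy \cite{LZ,RLB}. Yet the vortices of turbulent flows are neither smooth at the Gevrey level nor within a negative power of $\al$ of being symmetric. This leads to the following question.\smallskip

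{\bf Problem:} does a vortex become axisymmetric at the enhanced rate when the perturbation is rough and its size is independent of the Reynolds number?\smallskip

We show that in the disc the answer is yes, after a waiting time. We impose $u\cdot n=0$ and prescribe the vorticity on $\pa\D$. The case of zero boundary vorticity is the free boundary condition of \cite{Lions}. Thus
\[
v[f]=-\na^\perp Kf,\qquad K=(-\Delta)^{-1},\quad \na^\perp=(-\pa_2,\pa_1),
\]
where $\Delta$ is the Dirichlet Laplacian. We put $\om(t)=\Gamma w(\nu t)$, $\tau=\nu t$, $\al=\Gamma/\nu$, and denote by $\|\cdot\|$ the norm of $L^2(\D)$.

We call a smooth radial function $W(\tau,x)$ an {\it $M$-monotone vortex} on a time interval if, on that interval,
\[
\|W\|_{C^4(\overline\D)}+\|\pa_\tau W\|_{C^2(\overline\D)}\le M,\qquad b:=-\f{\pa_rW}{r}\ge\f1M .
\]
It solves the vorticity equation with the force $\pa_\tau W-\Delta W$. Unforced examples, on any bounded interval $[0,S)$, are the Oseen vortex $(\tau+\tau_0)^{-1}\cG(x/\sqrt{\tau+\tau_0})$, with any $\tau_0>0$, and the first Bessel mode. Another solution $w=W+g$ with the same force and boundary values satisfies
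\begin{equation}\label{eq:g}
\pa_\tau g+\al\,v[W+g]\cdot\na(W+g)=\Delta g,\qquad g|_{\pa\D}=0 .
\end{equation}
It is classical that data in $L^2(\D)$ give a unique solution, continuous in $L^2$ and smooth for positive times.

\begin{theorem}\label{thm:local}
For each $M\ge1$ there are positive constants $\e_0,\al_0,c,C$, depending only on $M$, with the following property. Let $W$ be an $M$-monotone vortex on $[0,S)$, $0<S\le\infty$. If $\al\ge\al_0$ and $\|g(0)\|\le\e\le\e_0$, then the solution of \eqref{eq:g} satisfies $\|g(\tau)\|\le C\e$ and
\begin{equation}\label{main}
\|g_{\ne}(\tau)\|\le C\e\exp\Big(-c\,\al^{\f13}\big(\tau-C\e^{\f13}\big)_+\Big),\qquad 0\le\tau<S .
\end{equation}
\end{theorem}

No relation between $\e$ and $\al$ is assumed. In the limit $\al\to\infty$, the asymmetric part becomes extinct at the finite time $C\e^{1/3}$. When $\e\le1/\al$ the waiting time can be absorbed in the constant. The rate $\al^{1/3}$ is optimal for every monotone vortex (Proposition \ref{prop:rate}).

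Our second result requires no smallness at all.

\begin{theorem}\label{thm:global}
There are absolute positive constants $T_*,c,C$ with the following property. Let $\nu>0$ and let $\om$ solve \eqref{NS} in $\D$, with $u\cdot n=\om=0$ on $\pa\D$ and with nonnegative initial vorticity $\om_0\in L^2(\D)\setminus\{0\}$. Set $\Rey(t)=\|u(t)\|/\nu$. Then
\[
\|\om_{\ne}(t)\|\le C\exp\big(-c\,\Rey(t)^{\f13}\big)\|\om(t)\|\qquad\text{for all }\ t\ge T_*/\nu .
\]
Moreover, $\Rey(t)\ge\Rey(0)\exp(-\nu t\|\om_0\|^2/\|u_0\|^2)$.
\end{theorem}

So, whatever merging and filamentation take place first, for fixed $\om_0$ and fixed $\nu t\ge T_*$ the asymmetry is $O(e^{-c'\nu^{-1/3}})$ as $\nu\to0$. A waiting time of order $1/\nu$ is necessary (Proposition \ref{prop:wait}). Some hypothesis on the data is also necessary, since solutions odd in $x_1$ have $\overline\om=0$ for all time.

In the plane we prove a time-averaged statement.

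\begin{theorem}\label{thm:plane}
Let $\al\ge1$ and let $w$ solve \eqref{SS} with data $w_0\in Y$ such that
\[
0\le w_0\le1,\qquad \int w_0=1,\qquad \int\xi w_0=0,\qquad \int w_0\log\f{w_0}{\cG}\le\e^2 .
\]
Then, with an absolute constant $C$,
\[
\int_0^\infty\|w_{\ne}(\tau)\|_{L^1(\R^2)}^2\,d\tau\le C\e^2\big(\e^{\f17}+\al^{-\f13}\big).
\]
\end{theorem}

The entropy method of \cite{GW} bounds this integral by $C\e^2$. Theorem \ref{thm:plane} shows that the mean lifetime of the asymmetry tends to zero as $\e\to0$ and $\al\to\infty$, in any order. We do not prove \eqref{main} in the plane: our iteration needs the vortex to remain monotone, and we cannot guarantee this in its Gaussian tail. We do not treat the no-slip condition, and we do not claim that the powers $\e^{1/3}$ and $\e^{1/7}$ are optimal.\smallskip

The key idea is to give up following the linearized evolution, and to use a resolvent estimate as a lower bound for the dissipation. For $f=f_{\ne}$ we prove that
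\[
\|f\|\lesssim\d\|\na f\|+\d^{-5}\|(\pa_\theta B+i\lambda)f\|_{H^{-1}},\qquad 0<\d\le1,
\]
where $\pa_\theta B$ is the linearized Euler operator. In the $H^{-1}$ norm, the nonlinear term of a perturbation of size $a$ is no worse than a viscous term with viscosity $a$. So we may take $\d^6\sim a+\al^{-1}$. Conservation of angular momentum bounds the total dissipation by $Ca^2$, uniformly in $\al$. It follows that, within a time of order $\d^2$, the perturbation is at some instant a smooth radial function plus a remainder of size $a/2$. We add the radial function to the vortex and start again. The time steps $(2^{-n}\e+\al^{-1})^{1/3}$ add up to \eqref{main}.

Several ingredients come from earlier work. The functional in Section 2 is a time-dependent version of Arnold's \cite{Ar}; see \cite{GS} for vortices and for the effect of viscosity. The wave operator in Section 4 and the splitting at the critical radius in Section 5 are taken from \cite{LWZ}. The absence of discrete modes for monotone vortices, apart from one mode with $|k|=1$, goes back to \cite{BDL}. Passing from a resolvent bound to a time-averaged bound is standard in control theory \cite{BZ}. Playing the dissipation against the inviscid dynamics is the method of \cite{CKRZ,FI} for passive scalars, and of \cite{LX} for perturbations of size $O(\nu)$. The use of the Dirichlet quotient in Section 7 follows \cite{FS}.

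\section{Energy estimate near a monotone vortex}

In Sections 2--6, $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $M$. The angular velocity of $W$ is
\[
\Om(\tau,r)=\f1{r^2}\int_0^rsW(\tau,s)\,ds .
\]
The elementary properties of $\Om$ and $b$ are collected in the appendix. Since $x\cdot v[f]=\pa_\theta Kf$, equation \eqref{eq:g} reads
\begin{equation}\label{eq:gB}
\pa_\tau g+\al\,\pa_\theta Bg=\Delta g-\al\dv(v[g]g),\qquad B=B(\tau)=\Om-bK .
\end{equation}

The next estimate holds for perturbations of any size, and $\al$ does not appear in it.

\begin{lemma}\label{lem:energy}
Let $W$ be $M$-monotone on $[s,s+\sigma]$ with $\sigma\le1$, and let $g$ solve \eqref{eq:g}. Then
\[
\sup_{s\le\tau\le s+\sigma}\|g(\tau)\|^2+\int_s^{s+\sigma}\|\na g\|^2d\tau\lesssim\|g(s)\|^2 .
\]
\end{lemma}

\begin{proof}
The function $z\mapsto W(\tau,\sqrt z)$ has derivative $-b/2\le-1/(2M)$ on $[0,1]$. Let $Z(\tau,\cdot)$ be its inverse, extended to $\R$ by the constant values $0$ and $1$. Define
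\[
m(\tau,y)=1/b\big(\tau,\sqrt{Z(\tau,y)}\big).
\]
The function $Z$ is Lipschitz in $(\tau,y)$, and $|\pa_rb|\lesssim r$, $|\pa_\tau b|\lesssim1$. Hence $m$ is Lipschitz in $(\tau,y)$ with constant $\lesssim1$, and $1\lesssim m\lesssim1$. As $m(\tau,W)\pa_rW=-r$, there is a primitive $N(\tau,\cdot)$ of $m(\tau,\cdot)$ such that $N(\tau,W)=-r^2/2$. With $w=W+g$, set
\[
\cH=\int_\D\int_0^g(g-y)\,m(\tau,W+y)\,dy\,dx,\qquad P=\int_0^gm(\tau,W+y)\,dy=N(\tau,w)+\f{r^2}2 .
\]
Then $\cH$ is comparable to $\|g\|^2$, and
\[
\f{d\cH}{d\tau}\le\int_\D P\,\big(\Delta g-\al\,v[w]\cdot\na w\big)\,dx+C\|g\|^2 .
\]
The transport term vanishes. Indeed, $\int N(\tau,w)\,v[w]\cdot\na w=0$, and
\begin{equation}\label{angular}
\int_\D\f{r^2}2\,v[w]\cdot\na w\,dx=-\int_\D w\,\pa_\theta Kw\,dx=0,
\end{equation}
because $K$ is selfadjoint and commutes with $\pa_\theta$. Since $P=0$ on $\pa\D$,
\[
\int_\D P\Delta g=-\int_\D m(\tau,w)|\na g|^2-\int_\D\big(m(\tau,w)-m(\tau,W)\big)\na W\cdot\na g\le-c\|\na g\|^2+C\|g\|^2 .
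\]
Gronwall's inequality completes the proof.
\end{proof}

\section{Reduction to one-dimensional operators}

In Sections 3--5 the time is frozen and functions are complex valued. We use the norm $\|F\|_{H^{-1}}=\|K^{1/2}F\|$. The linear estimate that we need is the following.

\begin{theorem}\label{thm:res}
Let $\lambda\in\R$ and $0<\d\le1$. If $f\in H^1_0(\D)$, $\overline f=0$ and
\[
(\pa_\theta B+i\lambda)f=F_0+\pa_\theta F_1+F_2,
\]
then
\[
\|f\|\lesssim\d\|\na f\|+\d^{-3}\big(\|F_0\|+\|F_1\|\big)+\d^{-5}\|F_2\|_{H^{-1}} .
\]
\end{theorem}

We identify $f(r)e^{ik\theta}$ with $f(r)$, and denote by $B_k,K_k,\Delta_k$ the restrictions of $B,K,\Delta$ to such functions. Up to a factor $2\pi$, $\|\cdot\|$ is then the norm of $L^2((0,1),rdr)$, and $\|\na f\|^2=\|f'\|^2+k^2\|f/r\|^2$. In the next two sections we prove the following one-dimensional estimate.

\begin{proposition}\label{prop:1D}
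Let $k\ne0$, $\mu\in\R$, $0<\d\le1$, and $f(r)e^{ik\theta}\in H^1_0(\D)$. Then $F=(B_k-\mu)f$ satisfies
\begin{equation}\label{1D}
\|f\|\lesssim\d\|\na f\|+\d^{-1}\|\na F\|+\d^{-2}\|F\| .
\end{equation}
\end{proposition}

Note that $F\in H^1_0$. Since $B_{-k}=B_k$, it is enough to consider $k\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:res}]
The angular modes are orthogonal for all the norms involved. After dividing the $k$-th mode of the equation by $ik$, we are reduced to proving
\begin{equation}\label{weak}
\|f\|\lesssim\d\|\na f\|+\d^{-3}\|F^a\|+\d^{-5}\|F^b\|_{H^{-1}}\quad\text{if}\quad(B_k-\mu)f=F^a+F^b .
\end{equation}
Let $J=(1-\d^4\Delta)^{-1}$. By the spectral theorem, $\|f-Jf\|\le\d^2\|\na f\|$, $\|\na Jf\|\le\|\na f\|$ and
\begin{equation}\label{J}
\d^{-1}\|\na JF\|+\d^{-2}\|JF\|\le2\min\big(\d^{-3}\|F\|,\ \d^{-5}\|F\|_{H^{-1}}\big).
\end{equation}
For $a\in C^2(\overline\D)$ we have
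\[
aJf-J(af)=-\d^4J\big(2\na a\cdot\na Jf+\Delta a\,Jf\big).
\]
We use this with $a=\Om$ and $a=b$, together with $JK=KJ$, and find
\[
(B_k-\mu)Jf=J\big(F^a+\d^4E\big)+JF^b,\qquad\|E\|\lesssim\|\na f\| .
\]
Now \eqref{weak} follows from \eqref{1D}, applied to $Jf$, and \eqref{J}.
\end{proof}

In the sequel we write $q=\Om-\mu$.

\section{Resolvent estimate of $B_1$}

In this section we prove Proposition \ref{prop:1D} for $k=1$.

\subsection{The wave operator}

Define
\[
p[f](r)=-\f1{r^3\Om'(r)}\int_0^rs^2f(s)\,ds,\qquad Tf=f-rb\,p[f] .
\]
For the Gaussian vortex, $T$ is conjugate to the operator introduced in \cite[Section 4]{LWZ}.

\begin{lemma}\label{lem:T}
For $f(r)e^{i\theta}\in H^1_0(\D)$, it holds that
\begin{itemize}
\item[1.] $TB_1f=\Om\,Tf$;
\item[2.] $\|Tf\|+|Tf(1)|\lesssim\|f\|$ and $\|\na Tf\|\lesssim\|\na f\|$;
\item[3.] $\|f\|\lesssim\|Tf\|+|Tf(1)|$.
\end{itemize}
\end{lemma}

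\begin{proof}
Let $\phi=K_1f$ and $I[f]=\int_0^rs^2f\,ds$. From $-\Delta_1\phi=f$ we get $I[f]=r\phi-r^2\phi'=-r^3(\phi/r)'$. Using $(r^3\Om')'=-r^3b$, we compute
\[
\Big(\Om I[f]+r^3\Om'\,\f\phi r\Big)'=r^2(\Om f-b\phi)=r^2B_1f .
\]
The bracket vanishes at $r=0$, so it equals $I[B_1f]$. Thus $p[B_1f]=\Om p[f]-\phi/r$, which gives the first property.

By Lemma \ref{lem:profile}, $\Om'=-r\kappa$ with $1\lesssim\kappa$ and $\|\kappa\|_{C^1}\lesssim1$. Therefore
\[
Tf=f-\f b\kappa\int_0^1s^2f(sr)\,ds .
\]
The bounds for $\|Tf\|$ and $\|\na Tf\|$ follow from $\|f(s\,\cdot)\|\le s^{-1}\|f\|$. As $f(1)=0$, we also have $Tf(1)=-b(1)p[f](1)$, and $|p[f](1)|\lesssim\|f\|$.

Finally, let $h=Tf$. Differentiation gives $p[f]'=h/(r^2\kappa)$. Hence
\[
|f|\le|h|+rb\,|p[f]|\lesssim|h|+|h(1)|+r\int_r^1\f{|h(s)|}{s^2}\,ds .
\]
Extend $h$ by zero for $r>1$. The last term equals $\int_1^\infty|h(sr)|s^{-2}ds$, whose norm is at most $\|h\|\int_1^\infty s^{-3}ds$. This proves the third property.
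\end{proof}

\subsection{Proof of Proposition \ref{prop:1D} for $k=1$}

Let $h=Tf$. By Lemma \ref{lem:T}, $qh=TF$. We distinguish three cases.\smallskip

{\bf Case 1.} $\mu\ge\Om(1)$.

We claim that $\|rh\|\lesssim\|\na TF\|$. If $\mu\ge\Om(0)$, then $|q|\gtrsim r^2$, so $\|rh\|\lesssim\|TF/r\|$. Otherwise $\mu=\Om(r_*)$ for some $r_*\in(0,1]$. Then $|q|\gtrsim r|r-r_*|$ and $TF(r_*)=0$, and the claim follows from Lemma \ref{lem:hardy}. Next,
\[
\|h\|^2\le\|rh\|\,\|h/r\|,\qquad|h(1)|^2=\int_0^1(r^3|h|^2)'\,dr\le3\|h\|^2+2\|rh\|\,\|h'\| .
\]
With Lemma \ref{lem:T}, this yields
\begin{equation}\label{unc}
\|f\|^2\lesssim\|\na f\|\,\|\na F\|,
\end{equation}
which implies \eqref{1D}.\smallskip

{\bf Case 2.} $0<\Om(1)-\mu\le\d^2$.

We have $(B_1-\Om(1))f=F-(\Om(1)-\mu)f$. So Case 1 gives $\|f\|^2\lesssim\|\na f\|(\|\na F\|+\d^2\|\na f\|)$, and \eqref{1D} follows.\smallskip

{\bf Case 3.} $\Om(1)-\mu>\d^2$.

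Here $q\ge\d^2$ on $[0,1]$. By Lemma \ref{lem:T},
\[
\|f\|\lesssim\|h\|+|h(1)|\le\d^{-2}\big(\|TF\|+|TF(1)|\big)\lesssim\d^{-2}\|F\| .
\]
This completes the proof for $k=1$.\qed

\section{Resolvent estimate of $B_k$, $k\ge2$}

For $k\ge2$, Proposition \ref{prop:1D} is a consequence of the next lemma. Indeed, $\|f\|^2\le\|\na f\|\|\na K_kf\|$, so the lemma gives \eqref{unc} for all $\mu$.

\begin{lemma}
Let $k\ge2$, $\mu\in\R$ and $f(r)e^{ik\theta}\in H^1_0(\D)$. Then $F=(B_k-\mu)f$ satisfies $\|\na K_kf\|\lesssim\|\na F\|$.
\end{lemma}

\begin{proof}
Let $r_*=0$ if $\mu\ge\Om(0)$, let $r_*=1$ if $\mu\le\Om(1)$, and let $\Om(r_*)=\mu$ otherwise. Then $q>0$ on $(0,r_*)$ and $q<0$ on $(r_*,1)$. Set
\[
u=K_kf+F/b=qf/b .
\]
Then $u\in H^1_0$, and $u(r_*)=0$ when $r_*>0$. As $\|\na(F/b)\|\lesssim\|\na F\|$, it suffices to show that $\|\na u\|\lesssim\|\na F\|$.

Let $U$ be either $(0,r_*)$ or $(r_*,1)$, and denote by $\|\cdot\|_U$ the norm on $U$. We test $-\Delta_k(u-F/b)=f=bu/q$ with $u\chi_U\in H^1_0$, and obtain
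\begin{equation}\label{test}
\|\na u\|_U^2-\int_U\f bq|u|^2\,rdr\le C\|\na F\|\,\|\na u\|_U .
\end{equation}
On $(r_*,1)$ the integral is nonpositive, so $\|\na u\|_U\lesssim\|\na F\|$.

Now let $U=(0,r_*)$. There $q\gtrsim r(r_*-r)$, and Lemma \ref{lem:hardy} gives
\begin{equation}\label{pot}
\int_U\f bq|u|^2\,rdr\lesssim\|u/r\|_U\,\|\na u\|_U .
\end{equation}
By Lemma \ref{lem:profile}, the positive function $\varphi=rq$ solves $-\Delta_1\varphi=(b/q)\varphi$ on $U$. For $\zeta\in C_0^\infty(U)$, integration by parts then shows that
\[
\int_U\Big(|\zeta'|^2+\f{|\zeta|^2}{r^2}-\f bq|\zeta|^2\Big)rdr=\int_U\varphi^2\big|(\zeta/\varphi)'\big|^2\,rdr\ge0 .
\]
The left-hand side is continuous for the norm $\|\na\zeta\|_U$, by the bound \eqref{pot}. By density, it is also nonnegative for $\zeta=u$. Hence \eqref{test} implies
\[
(k^2-1)\|u/r\|_U^2\lesssim\|\na F\|\,\|\na u\|_U .
\]
On the other hand, \eqref{test} and \eqref{pot} give $\|\na u\|_U\lesssim\|\na F\|+\|u/r\|_U$. Since $k^2-1\ge3$, these two inequalities yield $\|\na u\|_U\lesssim\|\na F\|$.
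\end{proof}

\section{Nonlinear enhanced dissipation}

In this section we prove Theorem \ref{thm:local} and show that its rate is sharp.

\subsection{Halving the perturbation}

\begin{proposition}\label{prop:step}
There is a constant $A\ge1$, depending only on $M$, with the following property. Let $\al\ge1$, $a>0$,
\[
\d=A\big(a+\al^{-1}\big)^{\f16},\qquad\sigma=A^6\d^2,
\]
and assume that $\sigma\le1$. Let $W$ be $2M$-monotone on $[s,s+\sigma]$, and let $g$ solve \eqref{eq:g} with $\|g(s)\|\le a$. Then there are a time $s'\in[s+\f13\al^{-1/2},s+\sigma]$ and a smooth radial solution $V$ of $\pa_\tau V=\Delta V$, $V|_{\pa\D}=0$, on $[s',\infty)$, such that
\[
\|g(s')-V(s')\|\le\f a2,\qquad\|V\|\lesssim a,\qquad\|V\|_{C^4}+\|\pa_\tau V\|_{C^2}\lesssim a^{\f16} .
\]
\end{proposition}

\begin{proof}
The implicit constants below do not depend on $A$. By Lemma \ref{lem:energy}, $\|g\|\lesssim a$ on $[s,s+\sigma]$ and $\int_s^{s+\sigma}\|\na g\|^2\lesssim a^2$. Let $d=\al^{-1/2}$, so that $d\le\sigma$. The interval $[s,s+\sigma]$ contains at least $\sigma/(2d)$ nonoverlapping intervals of length $d$. One of them, $I=[s_0,s_0+d]$, satisfies
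\begin{equation}\label{goodI}
\d^2\int_I\|\na g\|^2d\tau\lesssim\d^2a^2\f d\sigma=A^{-6}a^2d .
\end{equation}
Take $\chi\in C_0^\infty(I)$ with $0\le\chi\le1$, $|\chi'|\lesssim1/d$, and $\chi=1$ on the middle third of $I$. By \eqref{eq:gB}, the function $f=\chi(\tau)g_{\ne}$ solves, for all $\tau\in\R$,
\[
\al^{-1}\pa_\tau f+\pa_\theta B(s_0)f=F_0+\pa_\theta F_1+F_2,
\]
where
\[
F_0=\al^{-1}\chi'g_{\ne},\qquad F_1=\chi\big(B(s_0)-B(\tau)\big)g_{\ne},\qquad F_2=\chi\dv\big(\al^{-1}\na g-v[g]g\big)_{\ne} .
\]
We have $\al^{-1}d^{-1}=d$ and $|\pa_\tau\Om|+|\pa_\tau b|\lesssim1$. Since $\d^3\ge A^3d$, we get on $I$
\[
\d^{-3}\big(\|F_0\|+\|F_1\|\big)\lesssim\d^{-3}d\,a\le A^{-3}a .
\]
By the Sobolev inequality, $\|v[g]g\|\le\|v[g]\|_{L^4}\|g\|_{L^4}\lesssim\|g\|\|\na g\|$. Thus
\[
\d^{-5}\|F_2\|_{H^{-1}}\lesssim\d^{-5}\big(\al^{-1}+a\big)\|\na g\|\le\d\|\na g\| .
\]
We take the Fourier transform in $\tau$ and apply Theorem \ref{thm:res} at each frequency. Plancherel's theorem and \eqref{goodI} give
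\[
\int_I\|f\|^2d\tau\lesssim\int_I\big(\d^2\|\na g\|^2+A^{-6}a^2\big)d\tau\lesssim A^{-6}a^2d .
\]
Together with \eqref{goodI}, this provides a time $s'$ in the middle third of $I$ at which
\[
\|g_{\ne}(s')\|+\d\|\na g(s')\|\lesssim A^{-3}a .
\]

Let $V(s')$ be the projection of $\overline g(s')$ on the Dirichlet eigenspaces with eigenvalue at most $\d^{-2}$, and let $V(\tau)=e^{(\tau-s')\Delta}V(s')$. Then $V$ is radial, $\|V\|\lesssim a$, and
\[
\|g(s')-V(s')\|\le\|g_{\ne}(s')\|+\d\|\na g(s')\|\lesssim A^{-3}a .
\]
We fix $A$ so large that this is at most $a/2$. By elliptic regularity, $\|V\|_{H^{2j}}\lesssim\d^{-2j}a$ for $j\le3$. Agmon's inequality gives
\[
\|V\|_{C^4}\lesssim\|V\|_{H^4}^{\f12}\|V\|_{H^6}^{\f12}\lesssim\d^{-5}a\le a^{\f16} .
\]
The bound for $\pa_\tau V=\Delta V$ follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Let $a_n=2^{-n}\e$ and $\sigma_n=A^8(a_n+\al^{-1})^{1/3}$. We take $\e_0$ small and $\al_0$ large, so that $\sigma_n\le1$ for all $n$. We construct times $\tau_n$ and decompositions $W+g=W_n+g_n$ on $[\tau_n,S)$ such that $W_n$ is a $2M$-monotone vortex, $g_n$ solves \eqref{eq:g} with $W_n$ in place of $W$, and $\|g_n(\tau_n)\|\le a_n$.

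We start from $\tau_0=0$, $W_0=W$, $g_0=g$. If $\tau_n+\sigma_n\ge S$, the construction stops. Otherwise Proposition \ref{prop:step} gives a time $\tau_{n+1}=s'$ and a function $V_n$, and we set
\[
W_{n+1}=W_n+V_n,\qquad g_{n+1}=g_n-V_n .
\]
As $V_n$ solves the heat equation with zero boundary values, $g_{n+1}$ solves \eqref{eq:g} with $W_{n+1}$. Also $\|g_{n+1}(\tau_{n+1})\|\le a_{n+1}$. Finally, $|\pa_rV_j|/r\lesssim\|V_j\|_{C^2}$ and $\sum_ja_j^{1/6}\lesssim\e^{1/6}$. So $W_{n+1}$ is $2M$-monotone if $\e_0$ is small enough, independently of $n$.

Since $\f13\al^{-1/2}\le\tau_{n+1}-\tau_n\le\sigma_n$, the intervals $[\tau_n,\tau_n+\sigma_n]$ cover $[0,S)$. Let $\tau<S$ belong to the $n$-th one. By Lemma \ref{lem:energy},
\[
\|g_{\ne}(\tau)\|\le\|g_n(\tau)\|\lesssim2^{-n}\e,\qquad\|g(\tau)\|\le\|g_n(\tau)\|+\sum_{j<n}\|V_j(\tau)\|\lesssim\e .
\]
On the other hand,
\[
\tau\le\sum_{j=0}^n\sigma_j\le C\e^{\f13}+C(n+1)\al^{-\f13} .
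\]
Thus $n+1\ge C^{-1}\al^{1/3}(\tau-C\e^{1/3})_+$, and \eqref{main} follows.\qed

\subsection{Sharpness of the rate}

For $\e\le1/\al$, estimate \eqref{main} reads $\|g_{\ne}(\tau)\|\lesssim\e e^{-c\al^{1/3}\tau}$. The following result shows that $\al^{1/3}$ cannot be replaced by any larger order.

\begin{proposition}\label{prop:rate}
Let $W$ be $M$-monotone on $[0,S)$, $\al\ge8$, $0<\e\le1/\al$ and $g(0)=\e x_1/\|x_1\|$. There is $c=c(M)>0$ such that $\|g_{\ne}(\tau)\|\ge c\e$ for $\tau<\min(S,c\al^{-1/3})$.
\end{proposition}

\begin{proof}
Let $\ell=\al^{-1/3}$ and $\varphi_0=re^{-i\theta}$. Write $\varphi_0=\varphi+\varphi_1$ with $\varphi=\min(1,\f{1-r}\ell)\varphi_0$, and set $z(\tau)=\int_\D g\varphi\,dx$ and $q=\Om(\tau,r)-\Om(\tau,1)$. By Lemma \ref{lem:profile}, $K(b\varphi_0)=q\varphi_0$. Hence $q\varphi-K(b\varphi)=-q\varphi_1+K(b\varphi_1)$, and \eqref{eq:gB} gives
\[
z'+i\al\Om(\tau,1)z=i\al\int_\D\big(qg-bKg\big)\varphi_1-\int_\D\big(\na g-\al\,v[g]g\big)\cdot\na\varphi .
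\]
The function $\varphi_1$ is supported in the strip $\Sigma=\{1-\ell\le r\le1\}$, where $|q|\lesssim\ell$. Since $g$ and $Kg$ vanish on $\pa\D$, the Poincar\'e and trace inequalities give
\[
\|g\|_{L^1(\Sigma)}\lesssim\ell^{\f32}\|\na g\|,\qquad\|Kg\|_{L^1(\Sigma)}\lesssim\ell^2\|Kg\|_{H^2}\lesssim\ell^2\|g\| .
\]
Also $\|\na\varphi\|\lesssim\ell^{-1/2}$, and $\al\|v[g]g\|\lesssim\al\e\|\na g\|\le\|\na g\|$ for $\tau\le1$. Therefore
\[
|z'+i\al\Om(\tau,1)z|\lesssim\al^{\f16}\|\na g\|+\al^{\f13}\|g\| .
\]
By Lemma \ref{lem:energy}, $|z(\tau)|\ge|z(0)|-C\e\big((\al^{1/3}\tau)^{1/2}+\al^{1/3}\tau\big)$. It remains to note that $|z(0)|\gtrsim\e$ and $|z|\lesssim\|g_{\ne}\|$.
\end{proof}

\section{Flows with nonnegative vorticity}

In this section we prove Theorem \ref{thm:global}. All constants are absolute, and we regard $\om$ as a function of $\tau=\nu t$. Let $\lambda_1<\lambda_2$ be the two smallest Dirichlet eigenvalues of $\D$, and let $\phi_1=J_0(\sqrt{\lambda_1}\,r)$ be the first eigenfunction. For $\om\in H^1_0(\D)\setminus\{0\}$, set
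\[
E=\|v[\om]\|^2=\langle K\om,\om\rangle,\qquad Q=\|\om\|^2/E\ge\lambda_1,\qquad R=\om-QK\om .
\]
Then $\|\na R\|^2=\|\na\om\|^2-Q\|\om\|^2$. Along a solution, $E'=-2\|\om\|^2$ and $(\|\om\|^2)'=-2\|\na\om\|^2$, so that
\begin{equation}\label{quot}
E'=-2QE,\qquad Q'=-2\|\na R\|^2/E .
\end{equation}

\subsection{Decay of the Dirichlet quotient}

A nonnegative function cannot be close to a higher eigenfunction. We need this in a form which is uniform in the frequency.

\begin{lemma}\label{lem:pos}
If $\om\in H^1_0(\D)\setminus\{0\}$ is nonnegative, then $\|\na R\|^2\ge c\,(Q-\lambda_1)^2E$.
\end{lemma}

\begin{proof}
We may assume $Q>\lambda_1$. Define $\rho\in(0,1)$ by $\lambda_1\rho^{-2}=(Q+\lambda_1)/2$, so that $\lambda_1\le\rho^2Q\le2\lambda_1$. For $|y|\le1-\rho$, let $\varphi_y=\phi_1((x-y)/\rho)$ in $B(y,\rho)$, and $\varphi_y=0$ outside. Since $\om\ge0$ and the outer normal derivative of $\varphi_y$ is negative,
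\[
\int\na R\cdot\na\varphi_y=\int\na\om\cdot\na\varphi_y-Q\int\om\varphi_y\le\big(\lambda_1\rho^{-2}-Q\big)\int\om\varphi_y .
\]
As $\|\na\varphi_y\|=\|\na\phi_1\|$, this gives
\begin{equation}\label{ball}
(Q-\lambda_1)\int\om\varphi_y\le C\|\na R\|_{L^2(B(y,\rho))} .
\end{equation}

Let $0<\eta\le1/6$, and tile the plane by squares of side $\eta\rho$. Consider a square $\Sigma$ which contains a point $x$ with $|x|\le1-3\eta\rho$. Let $y$ be the point of $\{|y|\le1-\rho\}$ nearest to $x$. Then $\Sigma\subset B(y,(1-\eta)\rho)$, so $\varphi_y\ge c\eta$ on $\Sigma$. By Poincar\'e's inequality and \eqref{ball},
\begin{align*}
\|\om\|^2_{L^2(\Sigma)}&\le C\eta^2\rho^2\|\na\om\|^2_{L^2(\Sigma)}+(\eta\rho)^{-2}\Big(\int_\Sigma\om\Big)^2\\
&\le C\eta^2\rho^2\|\na\om\|^2_{L^2(\Sigma)}+\f{C_\eta\,Q}{(Q-\lambda_1)^2}\|\na R\|^2_{L^2(B(y,\rho))} .
\end{align*}
Each point lies in at most $C\eta^{-2}$ of these balls. The squares cover $\D$ except for part of the strip $1-|x|<3\eta\rho$, on which the $L^2$ norm of $\om$ is at most $C\eta\rho\|\na\om\|$. Summing, we obtain
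\[
\|\om\|^2\le C\eta^2\rho^2\|\na\om\|^2+\f{C_\eta\,Q}{(Q-\lambda_1)^2}\|\na R\|^2 .
\]
Now $\rho^2\|\na\om\|^2\le C\|\om\|^2+CQ^{-1}\|\na R\|^2$, and $Q^{-1}\le Q(Q-\lambda_1)^{-2}$. We fix $\eta$ small, absorb the term $C\eta^2\|\om\|^2$, and use $\|\om\|^2=QE$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

By \eqref{quot}, $Q$ is nonincreasing, which gives the lower bound on $\Rey(t)$. By the maximum principle, $\om(\tau)>0$ in $\D$ for $\tau>0$. So Lemma \ref{lem:pos} and \eqref{quot} give $Q'\le-2c(Q-\lambda_1)^2$, and therefore
\begin{equation}\label{Qdecay}
Q(\tau)-\lambda_1\le C/\tau,
\end{equation}
whatever the data and the viscosity.

Let $\tau\ge T_*\ge2$ and $s=\tau-1$. Write $\om(s)=\Gamma\phi_1+\widetilde\om$ with $\widetilde\om\perp\phi_1$, so that $\Gamma>0$. Expanding in eigenfunctions, we find
\[
\Big(1-\f{\lambda_1}{\lambda_2}\Big)\|\widetilde\om\|^2\le\|\om(s)\|^2-\lambda_1E(s)\le\f Cs\|\om(s)\|^2 .
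\]
For $T_*$ large, this gives $\|\widetilde\om\|\le CT_*^{-1/2}\Gamma$. By \eqref{quot} and \eqref{Qdecay}, the three quantities $\Gamma$, $\|\om(\tau)\|$ and $E(\tau)^{1/2}$ are then comparable. In particular, $\al=\Gamma/\nu$ is comparable to the Reynolds number at time $\tau$.

The function $W(\sigma)=e^{-\lambda_1\sigma}\phi_1$ solves the heat equation. It is $M$-monotone on $[0,2)$ for an absolute $M$, because $J_1(y)/y$ is positive on $[0,\sqrt{\lambda_1}]$. Moreover, $g(\sigma)=\om(s+\sigma)/\Gamma-W(\sigma)$ solves \eqref{eq:g}, and $\|g(0)\|\le\e:=CT_*^{-1/2}$. We fix $T_*$ so large that $\e\le\e_0$ and that the waiting time in \eqref{main} is at most $1/2$. If $\al\ge\al_0$, Theorem \ref{thm:local} at $\sigma=1$ gives
\[
\|\om_{\ne}(\tau)\|\le C\Gamma\exp\big(-c\al^{\f13}\big),
\]
which is the desired estimate. If $\al<\al_0$, that estimate follows from $\|\om_{\ne}\|\le\|\om\|$.\qed

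\subsection{Sharpness of the waiting time}

\begin{proposition}\label{prop:wait}
There are a nonnegative $\om_0\in C_0^\infty(\D)\setminus\{0\}$ and $c>0$ such that $\|\om_{\ne}(t)\|\ge c\|\om(t)\|$ for all $\nu>0$ and $0\le t\le c/\nu$.
\end{proposition}

\begin{proof}
Fix a radial $\zeta\in C_0^\infty(\D)$ with $\zeta\ge0$ and $\int\zeta=1$. Let $\om_0=\rho^{-2}\zeta((x-x_0)/\rho)$, where $|x_0|=1/2$ and $\rho\le1/4$. Then $\|\om(\tau)\|\le\|\om_0\|\le C/\rho$ and $E(0)\ge\f1{2\pi}\log\f1\rho-C$. Since $E'=-2\|\om\|^2$,
\[
E(\tau)\ge\f1{2\pi}\log\f1\rho-C\qquad\text{for }\ \tau\le\rho^2 .
\]
The mass of $\om$ is at most $1$. By \eqref{angular}, the quantity $\int(1-|x|^2)\om$ has derivative $-4\int\om$, so it is at most $3/4$. Hence $\gamma(r)=\int_{|x|<r}\om\,dx$ satisfies $\gamma(r)\le\min(1,Cr/\rho)$, and $\gamma(r)\le4/5$ for $r\le1/4$. It follows that
\[
\|v[\overline\om]\|^2=\f1{2\pi}\int_0^1\gamma(r)^2\,\f{dr}r\le\f{16}{25}\cdot\f1{2\pi}\log\f1\rho+C .
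\]
We fix $\rho$ so small that $\|v[\om_{\ne}]\|^2=E-\|v[\overline\om]\|^2\ge1$ for $\tau\le\rho^2$. Then $\|\om_{\ne}\|^2\ge\lambda_1$, while $\|\om\|\le C/\rho$.
\end{proof}

\section{The Oseen vortex in the plane}

In this section we prove Theorem \ref{thm:plane}. The entropy takes the place of Lemma \ref{lem:energy}, and \eqref{LWZ} takes the place of Theorem \ref{thm:res}. All constants are absolute.

\subsection{Linear and entropy estimates}

We recall from \cite{GW,Mae} that $L$ is selfadjoint and nonpositive in $Y$, that $\Lambda$ is skew-symmetric, and that $\ker\Lambda$ is spanned by the radial functions and $\pa_1\cG,\pa_2\cG$. The orthogonal projection $\Pi$ on $Y_\perp$ commutes with $L$ and $\Lambda$. Let $\|f\|_j=\|(1-L)^{j/2}f\|_Y$. For $f=\cG^{1/2}h$,
\begin{equation}\label{H1}
\|f\|_1^2=\|f\|_0^2+\int\cG\,|\na(f/\cG)|^2=\int\Big(|\na h|^2+\f{|\xi|^2}{16}|h|^2+\f12|h|^2\Big).
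\end{equation}
Together with $\|v[f]\|_{L^4}\le C\|f\|_{L^{4/3}}$, this shows that $\|\Lambda f\|_0\le C\|f\|_1$.

\begin{lemma}\label{lem:R}
Let $0<\d\le1$, $\beta=\d^{-6}$, $\lambda\in\R$, and $\cR=(i\lambda+\beta\Lambda-L)^{-1}\Pi$. Then
\[
\|\cR F\|_0\le C\min\big(\d^2\|F\|_0,\ \d\|F\|_{-1},\ \d^{-5}\|F\|_{-2}\big).
\]
\end{lemma}

\begin{proof}
Let $\|\phi\|_0=1$ and $\varphi=\cR^*\phi$, so that $(-i\lambda-\beta\Lambda-L)\varphi=\Pi\phi$. By \eqref{LWZ}, $\|\varphi\|_0\le C\d^2$. Pairing the equation with $\varphi$ and taking real parts gives $\|\varphi\|_1\le C\d$. Pairing it with $-L\varphi$ gives $\|L\varphi\|_0\le1+\beta\|\Lambda\varphi\|_0\le C\d^{-5}$. The lemma follows by duality.
\end{proof}

The solution $w$ remains nonnegative, with unit mass and zero first moments. The maximum principle and the $L^1$--$L^\infty$ estimate of \cite{CL} give
\[
\|w(\tau)\|_{L^\infty}\le\min\big(e^\tau,\ C(1-e^{-\tau})^{-1}\big)\le C,
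\]
uniformly in $\al$. Set $H=\int w\log(w/\cG)$ and $I=\int w|\na\log(w/\cG)|^2$. By \cite{GW}, $H'=-I$, and $H\le I$ by the logarithmic Sobolev inequality. Thus
\begin{equation}\label{ent}
H(\tau)\le\e^2e^{-\tau},\qquad\int_0^\infty I\,d\tau\le\e^2 .
\end{equation}

We write
\[
f=w-\cG=f_1+h^2,\qquad h=\sqrt w-\sqrt\cG,\quad f_1=2\sqrt\cG\,h .
\]
The inequality $\log y\le y-1$ gives $\|h\|^2_{L^2}\le H$, so $\|h\|_{L^2}\le\min(\e,\sqrt I)$. Moreover $I=\int\cG|\na(f_1/\cG)|^2$, so $\|f_1\|_1\le C\sqrt I$. From \eqref{H1} and the Ladyzhenskaya inequality we deduce
\begin{equation}\label{h2}
\|(1+|\xi|)h^2\|_{L^1}+\|h^2\|_{L^{4/3}}+\|h^2\|_{L^2}\le C\e\sqrt I .
\end{equation}
Since $f=h(\sqrt w+\sqrt\cG)$ and $w\le C$, we also have
\begin{equation}\label{fL}
\|f\|_{L^1}+\|v[f]\|_{L^4}\le C\|h\|_{L^2},\qquad\|f\|_{L^4}\le C\sqrt I .
\end{equation}

\subsection{Proof of Theorem \ref{thm:plane}}

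Let $\d=\max(\e^{1/14},\al^{-1/6})$. We must show that $\int_0^\infty\|f_{\ne}\|_{L^1}^2\le C\d^2\e^2$. By \eqref{ent} and \eqref{fL}, we may assume that $\d$ is small. Define $\rho$ by $e^{-\rho^2/9}=\d^6$. Let $\chi$ be a smooth radial cutoff, equal to $1$ for $|\xi|\le\rho$ and to $0$ for $|\xi|\ge\rho+1$, with $\|\chi\|_{C^2}\le C$. Multiplication by $\chi$ is bounded for $\|\cdot\|_j$, $|j|\le2$, uniformly in $\rho$. On the support of $\chi$ we have $\cG^{-1/2}\le C\d^{-8}$, and $\d^{-8}\e\le\d^6$. Hence \eqref{h2} and \eqref{fL} give
\begin{equation}\label{in}
\|\chi h^2\|_0+\|\chi L(h^2)\|_{-2}+\|\chi\dv(v[f]f)\|_{-1}\le C\d^6\sqrt I .
\end{equation}
For the last two terms we used duality, with $\|L(\chi\varphi)\|_0\le C\|\varphi\|_2$ and $\|\chi\varphi\|_1\le C\|\varphi\|_1$.

The $L^2$ and $L^4$ norms of $(1+|\xi|)\sqrt\cG$ on $\{|\xi|\ge\rho\}$ are at most $C\d^6$. Therefore
\begin{equation}\label{out}
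\|(1+|\xi|)(1-\chi)f\|_{L^1}+\|(1-\chi)f\|_{L^{4/3}}\le C\d^6\sqrt I .
\end{equation}
As $\chi$ is radial,
\[
[\Lambda,\chi]f=(1-\chi)v[f]\cdot\na\cG-v[(1-\chi)f]\cdot\na\cG .
\]
So \eqref{fL} and \eqref{out} imply
\begin{equation}\label{com}
\|[\Lambda,\chi]f\|_0\le C\d^6\sqrt I .
\end{equation}

Let $\beta=\d^{-6}$, $\gamma=\beta/\al\le1$ and $\zeta(\tau)=\min(1,\d^{-2}\tau)$. Set $y=\zeta\,\Pi(\chi f)$ for $\tau\ge0$, and $y=0$ for $\tau<0$. From $\pa_\tau f+\al\Lambda f+\al\dv(v[f]f)=Lf$ we obtain
\[
\gamma\pa_\tau y+\beta\Lambda y-Ly=\Pi(F_0+F_1+F_2),
\]
where
\begin{align*}
F_0&=\gamma\zeta'\chi f+\zeta\beta[\Lambda,\chi]f,\\
F_1&=\zeta\big(\gamma\chi Lf_1-L(\chi f_1)-\beta\chi\dv(v[f]f)\big),\\
F_2&=\zeta\big(\gamma\chi L(h^2)-L(\chi h^2)\big).
\end{align*}
By \eqref{in}, $\|F_1\|_{-1}\le C\sqrt I$ and $\|F_2\|_{-2}\le C\d^6\sqrt I$. We also have $\|\chi f\|_0\le2\e+C\d^6\sqrt I$. Together with \eqref{com}, this gives
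\[
\d^2\|F_0\|_0\le2\e\,\mathbf 1_{[0,\d^2]}(\tau)+C\d^2\sqrt I .
\]
We take the Fourier transform in $\tau$, and use Lemma \ref{lem:R}, Plancherel's theorem and \eqref{ent}:
\[
\int_0^\infty\|y\|_0^2\,d\tau\le C\int_0^\infty\big(\d^4\|F_0\|_0^2+\d^2\|F_1\|_{-1}^2+\d^{-10}\|F_2\|_{-2}^2\big)d\tau\le C\d^2\e^2 .
\]

The difference $(\chi f)_{\ne}-\Pi(\chi f)$ is the projection of $\chi f$ on the span of $\pa_1\cG,\pa_2\cG$. Its norm is at most $C|\int\xi\chi f|=C|\int\xi(1-\chi)f|$. Since $\|\cdot\|_{L^1}\le\|\cdot\|_0$, we infer from \eqref{out} that
\[
\|f_{\ne}\|_{L^1}\le\|y\|_0+C\d^6\sqrt I\qquad\text{for }\ \tau\ge\d^2 .
\]
For $\tau\le\d^2$ we use $\|f_{\ne}\|_{L^1}\le C\e$. Integrating in $\tau$ completes the proof.\qed

\section{Appendix}

Here we collect the elementary facts used in Sections 2--6.

\begin{lemma}\label{lem:profile}
For an $M$-monotone vortex, it holds that
\begin{itemize}
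\item[1.] $\|b\|_{C^2(\overline\D)}+\|\Om\|_{C^2(\overline\D)}+\|\pa_\tau b\|_{L^\infty}+\|\pa_\tau\Om\|_{L^\infty}\lesssim1$, and $|\pa_rb|\lesssim r$;
\item[2.] $\Om'=-r\kappa$ with $\kappa\ge\f1{4M}$ and $\|\kappa\|_{C^1}\lesssim1$; in particular,
\[
|\Om(r)-\Om(r_*)|\gtrsim r|r-r_*|\qquad\text{for }\ r,r_*\in[0,1];
\]
\item[3.] $(r^3\Om')'=-r^3b$, and $-\Delta_1\big(r(\Om-\mu)\big)=rb$ for all $\mu\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
From $r\pa_rW=\int_0^rs\Delta W\,ds$ and the definition of $\Om$, we have
\[
b(x)=-\int_0^1s\,(\Delta W)(sx)\,ds,\qquad\Om(x)=\int_0^1s\,W(sx)\,ds .
\]
These formulas give the first property, since $b$ is radial and hence $\na b(0)=0$. Differentiating the second one gives $\Om'=-r\kappa$ with $\kappa=\int_0^1s^3b(sr)\,ds$. Thus $|\Om(r)-\Om(r_*)|\ge|r^2-r_*^2|/(8M)$. Finally, $r^3\Om'=-\int_0^rs^3b\,ds$, and $\Delta_1(r(\Om-\mu))=r^{-2}(r^3\Om')'$.
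\end{proof}

\begin{lemma}\label{lem:hardy}
Let $0<r_*\le1$ and $u(r_*)=0$. Let $U$ be $(0,r_*)$, $(r_*,1)$ or $(0,1)$. In $L^2(U,rdr)$, we have
\[
\Big\|\f u{r-r_*}\Big\|\le2\|u'\|+\Big\|\f ur\Big\| .
\]
\end{lemma}

\begin{proof}
Apply the one-dimensional Hardy inequality, on each side of $r_*$, to $r^{1/2}u$.
\end{proof}

\end{document}
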